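\documentclass[11pt,hidelinks]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{proposition*}{Proposition}
\theoremstyle{definition} \newtheorem*{definition}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\FF}{\mathbb F}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\C}{C}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\head}{head}
\DeclareMathOperator{\tail}{tail}

\title{Explicit superconcentrators and good codes of depth 3\\ with almost optimal size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The smallest superconcentrators of depth 3 with $N$ inputs have $\Theta(N\log\log N)$ edges,
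but they are obtained with the probabilistic method.
We construct in time $\poly(N)$ a superconcentrator of depth 3 with $N(\log\log N)^{O(1)}$ edges.
The previous explicit bound was $N(\log N)^{O(1)}$.
We also construct asymptotically good binary codes that are encoded by XOR-circuits of depth 3
with $N(\log\log N)^{O(1)}$ wires.
Both sizes are optimal up to the exponent of $\log\log N$.

The main step is a bipartite graph that shrinks the universe by a factor $2^{\Omega(\Delta)}$,
has a matching for each set of density $2^{-\Delta}$, and has left degree $\poly(\log \Delta)$.
\end{abstract}

\section{Introduction}

We make two classical objects of depth 3 explicit, with almost no loss in size.
Here \emph{explicit} means that an object with $N$ inputs is computed deterministically in time $\poly(N)$.
The first object is due to Valiant~\cite{Val76}.

\begin{definition}
An acyclic directed graph with $N$ inputs and $N$ outputs is a \emph{superconcentrator} if,
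for all $k \le N$, any $k$ inputs can be joined to any $k$ outputs by $k$ node-disjoint paths.
Its \emph{size} is the number of edges and its \emph{depth} is the length of a longest path.
\end{definition}

\noindent
In depth 2, the minimal size is $\Theta(N \log^2 N/\log\log N)$, see~\cite{RT00}.
Alon and Pudl\'ak~\cite{AP94} showed that a third layer brings it down to $\Theta(N \log\log N)$.
Explicit constructions have not been able to use this layer:
to our knowledge, the smallest explicit graphs of depth at most 3 have depth 2.

\begin{center}
Superconcentrators of depth at most 3. Only the first row is not explicit.

\smallskip
\begin{tabular}{|l|l|l|}
\hline
size & depth & reference \\
\hline
$\Theta(N \log\log N)$ & 3 & \cite{AP94} \\
$O(N^{4/3})$ & 3 & \cite{Alo85} \\
$N^{1+o(1)}$ & 2 & \cite{WZ99} \\
$N (\log N)^{O(1)}$ & 2 & \cite{TUZ07} \\
$N (\log\log N)^{O(1)}$ & 3 & theorem~\ref{th:sc} \\
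\hline
\end{tabular}
\end{center}

\begin{theorem}\label{th:sc}
For each $N$ there is an explicit superconcentrator of depth 3 and size $N(\log\log N)^{O(1)}$.
\end{theorem}

\noindent
The second object is an encoder for a \emph{good} code, that is, a code with constant rate and constant relative distance.
G\'al, Hansen, Kouck\'y, Pudl\'ak and Viola~\cite{GHKPV13} proved that in depth 3,
with gates of unbounded fan-in, $\Theta(N\log\log N)$ wires are necessary and sufficient.
Their circuits are random, and so are those in~\cite{DL24}.
Spielman's explicit encoders~\cite{Spi96} have logarithmic depth.
Those of Chen and Tell~\cite{CT19} have depth $d \ge 4$, use $N^{1+2^{-\Omega(d)}}$ wires, and have rate $\Omega(1/\log N)$.

\begin{theorem}\label{th:codes}
For each $N$ there is an explicit circuit of XOR gates with depth 3 and $N(\log\log N)^{O(1)}$ wires
that encodes a binary code with dimension $N$, length $O(N)$ and distance $\Omega(N)$.
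\end{theorem}

\noindent
The exponents in both theorems are large constants.
We do not reach the exact bound $O(N \log\log N)$, which remains open.

The difficulty is in the first layer.
It has to move each set of density $2^{-\Delta}$ into a universe that is smaller by a factor $2^{\Omega(\Delta)}$,
and $\Delta$ can be as large as $\log N$.
Random graphs do this with constant degree.
The explicit graphs in~\cite{CRVW02,TUZ07,GUV09,BZ26} have degree $(\log N)^{\Omega(1)}$ for such~$\Delta$.
Both theorems follow from the next statement, in which a \emph{unique neighbor} of $S$
is a right node adjacent to exactly one element of~$S$.

\newcommand{\mainprop}{
There are constants $\eps>0$ and $\Delta_0$ such that for all integers $\Delta_0 \le \Delta \le n$,
there is an explicit bipartite graph with left size $2^n$, right size $2^{n-\lceil \eps\Delta\rceil}$
and left degree $\poly(\log\Delta)$, in which each left set $S$ with $|S| \le 2^{n-\Delta}$ has
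at least $|S|$ neighbors and at least $2^{-\sqrt\Delta}|S|$ unique neighbors.}

\begin{proposition}\label{prop:main}
\mainprop
\end{proposition}

\noindent
We view the neighbors of a string $x$ as short hash values, indexed by seeds,
and we measure progress by the Kolmogorov complexity that is left in $x$ when the hash value is known.
The small degree has two sources.

The first is that an input can supply its own seed.
If $x$ is still complex given a part $u$, then a long seed for hashing $u$ can be drawn from~$x$.
This technique is from Nisan and Ta-Shma~\cite{NT99}.
It is applied to dispersers in~\cite{TUZ07}, and to expanders by Bauwens and Zimand~\cite[lemma 3.1]{BZ26}.
These constructions try all positions at which $x$ can be split, which costs a factor $|x|$ in the degree.
Lemma~\ref{lem:self} is a version in which $u$ is any string and no position is guessed.

The second is a recursion that lowers the complexity from $k$ to $k'$.
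Encode $x$ with a Reed--Solomon code of constant length.
Either most symbols leave complexity at most $\sqrt{kk'}$ in~$x$,
and then one random symbol does half of the work.
Or many symbols leave more than this, and then $x$ supplies seeds that do half of the work for each of them.
We output the hash values for both cases, and all recursive calls share one seed.
Hence each of the $O(\log\log |x|)$ levels multiplies the degree only by a constant.
See section~\ref{ss:low}.

\section{Application: superconcentrators and codes}\label{sec:apps}

Here we derive the two theorems from proposition~\ref{prop:main}.
Splitting the set sizes into ranges is the approach of~\cite{DDPW83,AP94,GHKPV13}.
Logarithms are binary.

For each $V$ that is a power of 4, the Margulis--Gabber--Galil graph on $V$ nodes is given by 8 explicit permutations,
and its nontrivial eigenvalues have absolute value at most $5\sqrt2$, see~\cite[theorem 8.2]{HLW06}.
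By the expander mixing lemma, the number $e_t(A,A')$ of walks of length $t$ from a set $A$ to a set $A'$ satisfies
\begin{equation}\label{eq:mix}
\big| e_t(A,A') - 8^t|A||A'|/V \big| \;\le\; (5\sqrt2)^t \sqrt{|A||A'|} \;\le\; 8^{0.941t}\sqrt{|A||A'|}.
\end{equation}
For $0<\delta<1$, take the least $t$ with $8^{-0.059t} < \delta$.
The walks of length $t$ form a bipartite graph on $V+V$ nodes, which we call the \emph{$\delta$-joining graph}.
Its degree depends only on $\delta$ and is at most $8\delta^{-17}$.
By~\eqref{eq:mix}, it has an edge between any left set and any right set that both have size at least $\delta V$.

\begin{corollary}\label{cor:iterate}
Let $\Delta \le n$ be large, and let $M$ be the least power of 4 with $M \ge 2^{n-0.998\Delta}$.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item There is an explicit graph with left size $2^n$, right size $M$ and left degree $\poly(\log\Delta)$,
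in which each left set of size at most $2^{n-\Delta}$ can be matched into the right side.
\item There is an explicit $M \times 2^n$ matrix $A$ over $\FF_2$ with $\poly(\log\Delta)$ ones per column,
such that $\wt(Ax) \ge 2^{-O(\sqrt\Delta)}\wt(x)$ for each $x$ of Hamming weight $\wt(x) \le 2^{n-\Delta}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Start with $(n',\Delta') = (n,\Delta)$.
While $\Delta' > \Delta/1000$, take the graph of proposition~\ref{prop:main} for $(n',\Delta')$,
decrease $n'$ by $\lceil\eps\Delta'\rceil$, and decrease $\Delta'$ by $\lceil\eps\Delta'\rceil+\lceil\sqrt\Delta\rceil$.
This stops after $O(1)$ steps with $n' \le n - 0.998\Delta$.
Each graph handles sets that are at least $2^{\sqrt\Delta}$ times larger than those of the previous one,
and this factor exceeds all the degrees.

For (a), compose the graphs.
Each set $S$ of size at most $2^{n-\Delta}$ has at least $|S|$ neighbors, so Hall's theorem applies.
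For (b), multiply their adjacency matrices over $\FF_2$.
One step increases the weight at most by the degree, so the weight stays in the allowed range.
Each unique neighbor of the support gives a 1, so one step decreases the weight at most by a factor $2^{\sqrt\Delta}$.
Finally, pad the right side to size~$M$.
\end{proof}

\noindent
In both proofs below we may assume that $N = 2^n$ is a large power of~4, because superfluous inputs can be dropped.
Let $\Delta_1$ be a large constant and let $\Delta_{j+1} = \min(n, \lfloor 1.005\Delta_j\rfloor)$.
We have $\Delta_{J+1} = n$ for some $J = \Theta(\log n)$.
Let $K_j = 2^{n-\Delta_j}$, thus $K_{J+1}=1$.
Let $M_j$ be the right size in corollary~\ref{cor:iterate} for $\Delta_j$,
let $\delta_j = 2^{-\Delta_j/100}$, and let $d_j \le 8\cdot 2^{0.17\Delta_j}$ be the degree of the $\delta_j$-joining graph.
For $j \le J$,
\begin{equation}\label{eq:ranges}
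\delta_j M_j \le 4\cdot 2^{-0.003\Delta_j} K_{j+1}
\qquad\text{and}\qquad
M_j d_j^2 \le O(N 2^{-\Delta_j/2}).
\end{equation}

\begin{proof}[Proof of theorem~\ref{th:sc}]
Connect the inputs directly to the outputs with the $2^{-\Delta_1}$-joining graph.
For each $j \le J$, add two new sets $L_j$ and $R_j$ of $M_j$ nodes.
Connect the inputs to $L_j$ with the graph of corollary~\ref{cor:iterate}(a),
connect $L_j$ to $R_j$ with the $\delta_j$-joining graph,
and connect $R_j$ to the outputs with the mirror image of the first graph.
The depth is 3, and by~\eqref{eq:ranges} the size is $JN\poly(\log n) = N (\log\log N)^{O(1)}$.

Consider $k$ inputs and $k$ outputs.
Pair them greedily along direct edges, until fewer than $K_1$ of each are left.
Now suppose that fewer than $K_j$ of each are left.
Match these inputs into $L_j$ and these outputs into $R_j$.
Pair the two images greedily along edges from $L_j$ to $R_j$.
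Each pair completes a path, and we can continue until fewer than $\delta_jM_j \le K_{j+1}$ inputs are left.
Different values of $j$ use different middle nodes, so all paths are disjoint.
After step $J$, no input is left.
\end{proof}

\begin{proof}[Proof of theorem~\ref{th:codes}]
We use an explicit good linear code~\cite{Jus72} as a gadget.
On $d$ bits, it is computed in depth 1 with $O(d^2)$ wires.

Let $x \ne 0$ be the message.
For each $j \le J$, the first layer computes $A_jx$, where $A_j$ is the matrix of corollary~\ref{cor:iterate}(b) for~$\Delta_j$.
For the second layer, put $A_jx$ on the left side of the $\delta_j$-joining graph,
and apply the gadget to the $d_j$ bits seen by each right node.
Let $y_j$ be the concatenation of the results, and let $y_0 = x$.
By~\eqref{eq:ranges}, this layer has $O(N)$ wires and the strings $y_j$ have total length $O(N)$.

Some $y_j$ has relative weight $\Omega(1)$.
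If $\wt(x) \ge K_1$, this holds for $y_0$.
Otherwise $K_{j+1} \le \wt(x) \le K_j$ for some $j$, and then $\wt(A_jx) \ge \delta_jM_j$ by~\eqref{eq:ranges}.
Hence fewer than $\delta_jM_j \le M_j/2$ right nodes see only zeros.

Let $P = \lceil N/J\rceil$.
Repeat each $y_j$ cyclically to length $P\lceil |y_j|/P\rceil$, which at most halves its relative weight,
and cut it into $P$ equal chunks.
For each $i \le P$, the $i$-th chunks of $y_0,\ldots,y_J$ together have $\Theta(J)$ bits.
The third layer applies the gadget to them.
It has $O(N)$ outputs and $O(NJ)$ wires.
A constant fraction of these $P$ gadgets receive a nonzero input, so the output has weight $\Omega(N)$.
The first layer has $JN\poly(\log n)$ wires and dominates the size.
\end{proof}

\section{Three lemmas on hashing}\label{sec:lemmas}

Let $\C(x|w)$ be the plain Kolmogorov complexity of $x$ given~$w$.
Up to the end of section~\ref{ss:high}, $n$ is a large integer, $w$ is an arbitrary string,
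and all other strings have length at most $\poly(n)$.
Constants in $O(\cdot)$ are absolute.
All maps are computed by a fixed algorithm from $O(\log n)$ bits of parameters.
They run in time $2^{O(n)}$, so primes and irreducible polynomials can be found by exhaustive search.

We need two standard facts~\cite{SUV17}.
The first is the chain rule
\[
\C(x,y|w) = \C(x|w) + \C(y|x,w) \pm O(\log n).
\]
The second is that if a set of size $K$ can be enumerated from $w$ and $O(\log n)$ extra bits,
then its elements have complexity at most $\log K + O(\log n)$ given~$w$.

\subsection{A polynomial hash}

Fix positive integers $\ell,r,H,g$, the field $\FF$ of size $2^\ell$,
and an irreducible polynomial $I \in \FF[Y]$ of degree~$r$.
Read strings $u$ of a fixed length, at most $r\ell$, as polynomials $f \in \FF[Y]$ of degree less than~$r$.
Let $f_j = f^{H^j} \bmod I$.
The Parvaresh--Vardy hash of $u$ with seed $y \in \FF$ is
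\[
\E(u,y) = \big(y, f_0(y), \ldots, f_{g-1}(y)\big).
\]
The next lemma and its proof are from~\cite{GUV09}.
We repeat the argument to show that it allows each $u$ to have its own set of seeds.

\begin{lemma}\label{lem:pv}
Let $A$ and $K \le H^g$ be positive integers, and let $T \subseteq \FF^{g+1}$ have size less than $AK$.
Then fewer than $K$ strings $u$ satisfy $\E(u,y) \in T$ for at least $A + rHg$ seeds~$y$.
\end{lemma}

\begin{proof}
For $j<K$, let $M_j$ be the monomial in $Z_0,\ldots,Z_{g-1}$ whose exponents are the base-$H$ digits of~$j$.
Since $|T| < AK$, some nonzero $Q = \sum_{j<K} p_j(Y) M_j$ with all $\deg p_j < A$ vanishes on~$T$.
For each $u$ as in the statement, $Q(Y,f_0,\ldots,f_{g-1})$ has more roots than its degree, so it is the zero polynomial.
This remains true after dividing all $p_j$ by the largest power of $I$ that divides all of them.
Now reduce modulo~$I$.
We find that $f$ is a root of $\sum_{j<K} p_j Z^j$, a nonzero polynomial of degree less than $K$ over the field $\FF[Y]/I$.
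\end{proof}

\subsection{A condenser with at most one bad seed}

Let $q = 4^7$ and $\theta = 1.005$, thus $\frac23\theta = 0.67$.
Given a string $u$ of length $\ell$, let $\ell' = \lceil \ell/3\rceil+1$ and fix a prime $p$ with $2^{\ell'-1} < p < 2^{\ell'}$.
Cut $u$ into three pieces of at most $\ell'-1$ bits and read them as $a_1,a_2,a_3 \in \FF_p$.
For $s \in \{1,\ldots,q\}$, let
\[
\head_s(u) = (a_1 + sa_2,\; a_3 + sa_2^2)
\qquad\text{and}\qquad
\tail(u) = a_2 .
\]
These strings have $2\ell'$ and $\ell'$ bits, and together they determine~$u$.

Condensers with a constant number of seeds were obtained from sum-product and incidence theorems in~\cite{BKSSW10,Raz05,Zuc07},
and we adapt the one in~\cite{Zuc07}.
Up to a change of coordinates, the heads are the vertical projections of the Heisenberg group.
Their relation to incidences appears in~\cite{FOP20,CPT25}.

Let $I(M)$ be the maximal number of incidences between $M$ points and $M$ lines in $\FF_p^2$.
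Stevens and de Zeeuw~\cite[theorem 3]{SZ17} proved that $I(M) = O(M^{22/15})$ if $M = O(p^{15/11})$.
Vinh~\cite{Vin11} proved that $I(M) \le M^2/p + M\sqrt p$.
Using the first bound for $M \le p^{4/3}$ and the second one otherwise, we get
\begin{equation}\label{eq:inc}
I(M) = O(M^{1.49}) \qquad\text{for all } M \le p^{1.96}.
\end{equation}

\begin{lemma}\label{lem:cond}
Let $u$ have length $\ell$ with $\log n \le \ell \le n$, and let $\kappa \le \min(\C(u|w),\, 0.96\ell)$.
Then all $s \le q$, with at most one exception, satisfy $\C(\head_s(u)|w) \ge 0.67\kappa - O(\log n)$.
\end{lemma}

\begin{proof}
Let $s \ne s'$ and let $k$ be the larger of the complexities of the two heads given~$w$.
We must show that $k \ge 0.67\kappa - O(\log n)$.
This is clear if $k \ge 0.65\ell$, so assume otherwise.
Then $M = 2^{k+1}$ is at most $p^{1.96}$.

Let $(X,Y)$ and $(X',Y')$ be the two heads of any string of length $\ell$, and let $\tau = s-s'$.
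They determine the string, because $X-X' = \tau a_2$.
They also satisfy $\tau(Y-Y') = (X-X')^2$, which means that
\[
\text{the point } (X,\; \tau Y - X^2) \quad\text{lies on the line}\quad \xi \mapsto -2X'\xi + X'^2 + \tau Y'.
\]
The point determines $(X,Y)$ and the line determines $(X',Y')$.
Fewer than $M$ heads have complexity at most $k$ given~$w$.
Hence at most $I(M)$ strings have two such heads, and these strings can be enumerated.
One of them is $u$, so~\eqref{eq:inc} gives $\kappa \le 1.49k + O(\log n)$.
Finally, $1/1.49 > 0.67$.
\end{proof}

\subsection{Hashing with a seed that is drawn from the input}

Suppose that $x$ is complex given~$u$.
We condense $x$ several times and use the result as a seed to hash~$u$.
In the statement, $z$ stands for other hash values of $u$ that are already known.

\begin{lemma}\label{lem:self}
Let $m \le n$, $t$ and $\kappa \le G \le \poly(n)$ be positive integers with
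\[
0.67^t\kappa \ge \log^3 n \qquad\text{and}\qquad \theta^t\kappa \le 0.96m .
\]
There are maps $W_\sigma(u,x)$, indexed by $\sigma \in \{1,\ldots,q\}^t$, for $|u| \le n$ and $|x| = m$,
with output length at most $10\,(G/\kappa)\,\theta^{-t}m$ and the following property.
If $\C(x|u,w) \ge \kappa$, then for at least $(q-1)^t$ values of $\sigma$ and for all $z$,
\[
\C(z|u,w) \le \log^2 n \;\text{ and }\; \C(u|z,w) \le G
\quad\Longrightarrow\quad
\C(u \,|\, W_\sigma(u,x),z,w) = O(\log n).
\]
\end{lemma}

\begin{proof}
Let $x_0 = x$ and $x_j = \head_{\sigma_j}(x_{j-1})$.
Then $(2/3)^jm \le |x_j| \le (2/3)^jm + 12$, and hence $0.67^j\kappa \le 0.96|x_j|$ for all $j \le t$.
Let $\beta\log n$ be the error term of lemma~\ref{lem:cond}.
Call $(\sigma_1,\ldots,\sigma_j)$ \emph{good} if
\[
\C(x_j|u,w) \ge 0.67^j\kappa - 4\beta\log n.
\]
The empty sequence is good, and by lemma~\ref{lem:cond}, each good sequence of length less than $t$ has at least $q-1$ good extensions.
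Thus at least $(q-1)^t$ values of $\sigma$ are good.

Let $L = 0.67^t\kappa$ and $\eta = \lfloor L/3\rfloor$.
We define $W_\sigma(u,x) = \E(u,y)$ for the seed $y = x_t$, with
$\ell = |y|$, $r = \lceil n/\ell\rceil$, $H = 2^\eta$ and $g = \lceil 2G/\eta\rceil$.
Since $G \ge L$, the output length is
\[
(g+1)\ell \;\le\; \frac{9G}{L}\cdot 1.1\,(2/3)^t m \;\le\; 10\,(G/\kappa)\,\theta^{-t}m.
\]

Fix a good $\sigma$ and a string $z$ that satisfies the two assumptions.
Let $w' = (z,w)$ and
\[
k = \C(y|u,w'), \qquad \tau = \C(\E(u,y)|w').
\]
We have $k \ge L - \log^2 n - O(\log n) \ge 2\eta$ and $\tau \le G + k + O(\log n)$.
Let $T$ be the set of elements of $\FF^{g+1}$ with complexity at most $\tau$ given~$w'$, thus $|T| < 2^{\tau+1}$.

The set $\{y' : \E(u,y') \in T\}$ contains $y$ and can be enumerated from $u$, $w'$ and $O(\log n)$ bits.
Hence it has at least $2A$ elements, for an integer $A$ of the form $2^{k - O(\log n)}$.
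Since $k \ge 2\eta$, we have $A \ge rHg$.
Let $K = \lceil 2^{\tau+1}/A\rceil$.
Then $K \le 2^{G+O(\log n)} \le H^g$.
By lemma~\ref{lem:pv}, $u$ belongs to a list of at most $K-1 < 2^{\tau+1}/A$ strings,
and this list can be enumerated from $w'$ and $O(\log n)$ bits.
Therefore $\C(u|w') \le \tau - k + O(\log n)$, and the chain rule gives
\[
\C(u,y|w') \le \tau + O(\log n).
\]
But $\E(u,y)$ is computed from $(u,y)$ and has complexity $\tau$ given~$w'$.
By the chain rule again, $\C(u,y \,|\, \E(u,y),w') = O(\log n)$.
\end{proof}

\section{Construction}

We first compress strings of complexity $n/\poly(\log n)$, and then strings of complexity $0.96n$.
In both cases $\poly(\log n)$ bits of complexity are lost.
The last subsection removes this loss and produces the graph.

\subsection{Strings of small complexity}\label{ss:low}

\begin{proposition}\label{prop:low}
For some constant $c_1$, there is a family of $\poly(\log n)$ maps from $n$ bits to at most $n/4$ bits with the following property.
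If $\C(x|w) \le n/\log^{c_1} n$, then some map $F$ in the family satisfies $\C(x|F(x),w) \le \poly(\log n)$.
\end{proposition}

\noindent
We reduce errors without adding seeds, as in~\cite{KPS85}.
Consider a family of maps $F_s$ in which the number of seeds is a power of~4.
Its \emph{$\delta$-amplification} $\widehat F_s$ concatenates the maps $F_{s'}$ for all neighbors $s'$ of $s$ in the $\delta$-joining graph.
If at least a fraction $\delta$ of the seeds have some property, then all but a fraction $\delta$ have a neighbor with this property.

We fix constants in the following order.
Let $D_1$ be the degree of the $\frac1{40}$-joining graph, and let $c \ge 16D_1$ be a power of~4.
Let $D_2$ be the degree of the $\frac1{100c}$-joining graph, and let $B$ be an integer with $2^{B-3} \ge 64cD_2$.
Next, let
\[
h = 2 + B\lceil\log\log n\rceil,
\]
and let $t$ be the least integer with $\theta^{t/2} \ge 2^{15}c\,8^h$.
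Both $h$ and $t$ are $\Theta(\log\log n)$.
Finally, let
\[
i_0 = \big\lceil\log (2^{t+1}\log^3 n)\big\rceil
\qquad\text{and}\qquad
j_0 = \big\lfloor\log(n\,\theta^{-t}c^{-h}/2)\big\rfloor .
\]
In the next claim, the length shrinks by a factor $2^a$, and the complexity drops from about $2^j$ to about $2^i$.
The recursion trades $a$ against $\log(j-i)$.

\begin{claim}\label{claim:rec}
Let $a,r \ge 0$ be integers whose \emph{level} $v = a + Br$ is at most~$h$.
Let $nc^{v-h} \le m \le n$, and let $i_0 \le i \le j \le j_0$ with $j - i \le 2^r$.
There is a family of maps $F_s$ from $m$ bits to at most $m/2^a$ bits, with $q^t(64c)^v$ seeds, such that
\[
\C(x|w) \le 2^j - v\log^2 n
\quad\Longrightarrow\quad
\Pr_s\big[\C(x|F_s(x),w) \le 4^v 2^i\big] \ge 0.9 .
\]
\end{claim}

\begin{proof}
We use induction on~$v$.
If $a = 0$, take the identity.
If $r = 0$ and $a \ge 1$, take the empty output, which suffices because $2^j \le 2\cdot 2^i$ and $v \ge 1$.

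Assume $a,r \ge 1$.
Let $k = \lfloor (i+j)/2\rfloor$ and $\kappa = 2^{k-1}$.
Both $k-i$ and $j-k$ are at most $2^{r-1}$.
Encode $x$ with a Reed--Solomon code into symbols $u_1,\ldots,u_{64c}$ of $m' = \lceil m/c\rceil$ bits,
any $c$ of which determine~$x$.
The induction hypothesis gives three families of level $v-1$, and we amplify them as indicated.
\begin{center}
\begin{tabular}{|l|l|l|l|l|}
\hline
family & $(a,r)$ & input length & $(i,j)$ & amplified with $\delta$ \\
\hline
$F^1$ & $(a-1,\;r)$ & $m'$ & $(i,j)$ & $1/40$ \\
$F^2$ & $(a+B-1,\;r-1)$ & $m$ & $(i,k)$ & $1/(100c)$ \\
$F^3$ & $(a+B-1,\;r-1)$ & $m'$ & $(k,j)$ & $1/(100c)$ \\
\hline
\end{tabular}
\end{center}
We also take the maps $W_\sigma$ of lemma~\ref{lem:self} for $m$, $t$, $\kappa$ and $G = 4^h\kappa$.
The assumptions of that lemma hold because $i_0 \le k \le j_0$.
We amplify these maps with $\delta = (1-1/q)^t$, which is below $1/(100c)$ for large~$n$.
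The corresponding degree is at most $8(1-1/q)^{-17t} \le 8\theta^{t/2}$.

A seed of the new family is a pair $(e,s)$, where $1 \le e \le 64c$ and $s$ is a seed of level $v-1$.
We reduce $s$ modulo $q^t$ to obtain a uniform seed for~$\widehat W$.
Define
\[
F_{e,s}(x) = \Big(\;
\widehat F^1_s(u_e),\quad
\widehat F^2_s(x),\quad
\big(\widehat F^3_s(u_{e'})\big)_{e' \le 64c},\quad
\big(\widehat W_s(u_{e'},x)\big)_{e' \le 64c}
\;\Big).
\]
The four parts have lengths at most
\[
\frac{D_1 m'}{2^{a-1}},\qquad
\frac{D_2 m}{2^{a+B-1}},\qquad
\frac{64c\,D_2 m'}{2^{a+B-1}},\qquad
64c\cdot 8\theta^{t/2}\cdot 10\cdot 4^h\theta^{-t}m .
\]
By the choice of $c$, $B$ and $t$, and since $a \le h$, each of these is at most $m/2^{a+2}$.

Now fix $x$ and $w$ with $\C(x|w) \le 2^j - v\log^2 n$.
Each symbol satisfies $\C(u_e|w) \le 2^j - (v-1)\log^2 n$, so the guarantees of $F^1$ and $F^3$ apply to it.
Call $e$ \emph{heavy} if $\C(x|u_e,w) \ge \kappa$.

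\medskip\noindent
\emph{Case 1: fewer than $c$ indices are heavy.}
A random $e$ is heavy with probability less than $1/64$.
Fix an $e$ that is not heavy.
Then $\C(x|u_e,w) < \kappa \le 2^k - (v-1)\log^2 n$,
so the guarantee of $F^2$ applies to $x$ with the condition $(u_e,w)$, which does not depend on~$s$.
For all but a fraction $\frac1{40} + \frac1{100c}$ of the seeds $s$, both
\[
\C\big(u_e \,\big|\, \widehat F^1_s(u_e),w\big)
\qquad\text{and}\qquad
\C\big(x \,\big|\, \widehat F^2_s(x),u_e,w\big)
\]
are at most $4^{v-1}2^i + O(\log n)$.
Adding them gives $\C(x|F_{e,s}(x),w) \le 4^v2^i$.
The total probability of failure is below $0.1$.

\medskip\noindent
\emph{Case 2: at least $c$ indices are heavy.}
Select $c$ of them, and let $u$ be the symbol at one of these indices.
For all but a fraction $\frac1{100c}$ of the seeds $s$, the string $z = \widehat F^3_s(u)$ satisfies
\[
\C(u|z,w) \le 4^{v-1}2^k + O(\log n) \le G .
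\]
Moreover, $\C(z|u,w) = O(\log n)$ for every~$s$.
Since the index is heavy, for all but a fraction $\frac1{100c}$ of the seeds,
$\widehat W_s(u,x)$ contains $W_\sigma(u,x)$ for some $\sigma$ with the property in lemma~\ref{lem:self}.
This property holds for all $z$ at once, so it does not matter that $z$ depends on~$s$.
By the union bound, with probability at least $0.98$,
all $c$ selected symbols have complexity $O(\log n)$ given $F_{e,s}(x)$ and~$w$.
They determine $x$, so $\C(x|F_{e,s}(x),w) = O(\log n) \le 2^i$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:low}]
Apply the claim with $a=2$, $r = \lceil\log\log n\rceil$, $m = n$, $i = i_0$ and $j = j_0$.
The level is~$h$.
The number of seeds $q^t(64c)^h$ and the loss $4^h2^{i_0}$ are $\poly(\log n)$,
and $2^{j_0} - h\log^2 n \ge n/\poly(\log n)$.
\end{proof}

\subsection{Strings of complexity $0.96n$}\label{ss:high}

\begin{proposition}\label{prop:high}
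For some constant $\gamma > 0$, there is a family of $\poly(\log n)$ maps from $n$ bits to at most $(1-\gamma)n$ bits with the following property.
If $\C(x|w) \le 0.96n$, then some map $F$ in the family satisfies $\C(x|F(x),w) \le \poly(\log n)$.
\end{proposition}

\begin{proof}
We first assume that $\C(x|w) \le n/100$, and obtain output length at most $0.8n$.
Let $u$ and $u'$ be the two halves of $x$, and let $\kappa = \lfloor n/\log^{c_1}n\rfloor$.
The family contains maps of two kinds, one for each of the following cases.
\begin{itemize}[leftmargin=*,label=--]
\item
If $\C(x|u,w) \le \kappa$, output $(u,F(x))$,
where $F$ is given by proposition~\ref{prop:low} for the condition $(u,w)$.
\item
Otherwise, output $(u',W_\sigma(u,x))$.
Here we apply lemma~\ref{lem:self} with $m = n$, $G = \lfloor n/50\rfloor$, empty $z$,
and the largest $t$ for which $\theta^t\kappa \le 0.96n$.
Then $t = O(\log\log n)$, so there are $\poly(\log n)$ values of $\sigma$, and $0.67^t\kappa \ge \log^3 n$.
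Since $\theta^t\kappa > 0.95n$, the hash value has length at most $10G/0.95 < n/4$.
\end{itemize}

For the general case, let $x_0 = x$ and $w_0 = w$, and for $j < 500$ let
\[
x_{j+1} = \tail(x_j)
\qquad\text{and}\qquad
w_{j+1} = (w_j, \head_{s_j}(x_j)).
\]
Note that $|x_j| \ge 3^{-j}n$.
We choose the seeds $s_j$ such that $\C(x_j|w_j) \le 0.96\cdot 0.33^j n + O(\log n)$.
If this holds for $j$, then lemma~\ref{lem:cond} applies with $\kappa = \C(x_j|w_j) - O(\log n)$.
For a suitable $s_j$, the chain rule gives $\C(x_{j+1}|w_{j+1}) \le 0.33\C(x_j|w_j) + O(\log n)$, as required.

Since $0.96\cdot 0.99^{500} < 0.01$, the first part of the proof applies to $x_{500}$ with the condition $w_{500}$.
We output the 500 heads and the compressed $x_{500}$.
The heads and $x_{500}$ determine $x$ and have $n + O(1)$ bits in total, and the compression saves at least $3^{-500}n/5$ bits.
The choice of the seeds $s_j$ multiplies the number of maps by a constant.
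\end{proof}

\subsection{From short strings to sparse sets}

It remains to deal with sets of density $2^{-\Delta}$ in $\{0,1\}^n$.
As in the zig-zag constructions of~\cite{CRVW02}, a spectral expander reduces the problem to strings of about $\Delta$ bits.

\begin{proposition*}[Restated]
\mainprop
\end{proposition*}

\begin{proof}
Let $b = 3\lfloor\Delta/3\rfloor$, and let $\mathcal F$ be the family of proposition~\ref{prop:high} for strings of length~$b$.
There is an integer $\lambda = \poly(\log b)$ such that for each nonempty $X \subseteq \{0,1\}^b$ with $|X| \le 2^{0.95b}$,
\begin{equation}\label{eq:image}
|F(X)| \ge 2^{1-\lambda}|X| \qquad\text{for some } F \in \mathcal F .
\end{equation}
Indeed, let $w$ be the list of elements of $X$, and pick $x \in X$ with $\C(x|w) \ge \log|X| - 1$.
Since $\C(x|w) \le \log|X| + O(1) \le 0.96b$, some $F$ satisfies
\[
\log|X| - 1 \;\le\; \C(F(x)|w) + \poly(\log b) \;\le\; \log|F(X)| + \poly(\log b).
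\]

\medskip\noindent
\emph{The graph.}
Let $V$ be the least power of 4 with $V \ge 2^{n-b}$.
Identify the left nodes with distinct walks of length $b/3$ in the Margulis--Gabber--Galil graph on $V$ nodes.
The \emph{label} $x \in \{0,1\}^b$ of a walk is its sequence of permutations.
A \emph{class} consists of all walks with a given start, or of all walks with a given end.
Walks in the same class have different labels.
A \emph{cell} is a triple consisting of a class, a map $F \in \mathcal F$ and a value of~$F$.
It contains the walks of the class whose label has this value.

Take the hash $\E$ of lemma~\ref{lem:pv} with
\[
H = 2,\qquad g = \lambda,\qquad \ell = \Big\lfloor\frac{\gamma b}{2(\lambda+1)}\Big\rfloor,\qquad r = \lceil b/\ell\rceil = O(\lambda),
\]
and fix a set $\mathcal Y$ of $6r\lambda$ seeds.
Join a walk with label $x$ to the right node $(Z,\E(x,y))$, for each cell $Z$ that contains it and each $y \in \mathcal Y$.

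The left degree is $2|\mathcal F||\mathcal Y| = \poly(\log\Delta)$.
Since $V \le 2^{n-b+1}$, the right size is at most
\[
2V\cdot|\mathcal F|\cdot 2^{(1-\gamma)b}\cdot 2^{\gamma b/2} \;\le\; 2^{n-\lceil\gamma\Delta/3\rceil}
\]
for large $\Delta$.
We take $\eps = \gamma/3$ and pad with isolated nodes.
The graph is computed in time $2^{O(n)}$.

\medskip\noindent
\emph{Small cells.}
Let $S$ be a left set with $|S| \le 2^{n-\Delta}$.
Call a cell \emph{small} for $S$ if it contains at least 1 and at most $2^\lambda$ elements of~$S$.
We show that there are at least $2^{-\lambda-1}|S|$ small cells.

Let $R = 2^{0.95b}$.
Let $A$ be the set of nodes where more than $R$ walks of $S$ start, and let $A'$ be the set of nodes where more than $R$ of them end.
Both sets have size at most $|S|/R$.
By~\eqref{eq:mix} and $|S| \le V$, the number of walks from $A$ to $A'$ is at most
\[
\frac{2^b|S|^2}{VR^2} + \frac{2^{0.941b}|S|}{R} \;\le\; \big(2^{-0.9b} + 2^{-0.009b}\big)|S| \;\le\; |S|/2 .
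\]
Hence at least half of $S$ lies in classes with at most $R$ elements of~$S$.
Let $X$ be the set of labels of $S$ in such a class, and take $F$ as in~\eqref{eq:image}.
At most $2^{-\lambda}|X|$ values of $F$ have more than $2^\lambda$ preimages in~$X$.
Thus the class contains at least $2^{-\lambda}|X|$ small cells, and summing over the classes gives the bound.

\medskip\noindent
\emph{Expansion.}
Suppose that a small cell contains $K \le 2^\lambda$ elements of~$S$.
Apply lemma~\ref{lem:pv} with $A = 4r\lambda$ to the set $T$ of their hash values.
It shows that they have at least $4r\lambda K$ neighbors among the right nodes of this cell.
They send only $6r\lambda K$ edges to these nodes, so one of these nodes receives exactly one edge from~$S$.
Therefore each small cell gives a unique neighbor, and $S$ has at least
$2^{-\lambda-1}|S| \ge 2^{-\sqrt\Delta}|S|$ of them.

Finally, we count all neighbors.
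While $S$ is not empty, select a cell that is small for the current set and remove its $K$ elements.
They have at least $K$ neighbors among the right nodes of this cell.
No cell is selected twice, and different cells have different right nodes.
Hence the original set has at least $|S|$ neighbors.
\end{proof}

\end{document}
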